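\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{mlemma}{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ind}{\operatorname{ind}}
\let\p\partial

\begin{document}
\title{Dehn fillings and Stolz's positive scalar curvature groups in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stolz's group $R_n(\Gamma)$ contains the obstructions to extending a metric of positive scalar curvature (psc) from the boundary of a spin $n$-manifold over $B\Gamma$ to its interior. We prove that $R_4(\Gamma)$ is finitely generated for every finite group $\Gamma$, and that the index map $R_4(\Gamma)\to KO_4(C^*\Gamma)$ is an isomorphism when $\Gamma$ is trivial or of order two. In particular, every closed spin psc-manifold of dimension three is a spin psc-boundary. We also compute the three-dimensional spin psc-bordism group of every right-angled Coxeter group. The proofs realize changes of Dehn filling by psc-bordisms and show that the classes of lens spaces form a modular symbol.
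\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Stolz's groups}
Let $\Gamma$ be a discrete group. A \emph{$\Gamma$-structure} on a manifold consists of an orientation, a spin structure and a principal $\Gamma$-cover. Metrics on manifolds with boundary are always products near the boundary.

We write $P_n(\Gamma)$ for the group of closed $n$-manifolds with a $\Gamma$-structure and a psc-metric, modulo bordisms carrying the same data. Stolz's group $R_n(\Gamma)$ is the bordism group of compact $n$-manifolds with a $\Gamma$-structure and a psc-metric on the boundary only. There is an exact sequence
\begin{equation}\label{eq:stolz}
P_n(\Gamma)\to\Omega_n^{\Spin}(B\Gamma)\to R_n(\Gamma)\to P_{n-1}(\Gamma)\to\Omega_{n-1}^{\Spin}(B\Gamma).
\end{equation}
In high dimensions the groups $R_n(\Gamma)$ control the existence of psc-metrics and their classification up to concordance, see \cite{St1,St2}. The Dirac operator defines an index map
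\[
\theta:R_n(\Gamma)\to KO_n(C^*\Gamma),
\]
and Stolz conjectured that $\theta$ becomes an isomorphism once the Bott manifold is inverted.

Many lower bounds for these groups are known, for instance \cite{BG,PS,SZ}. Upper bounds are harder, because they concern every psc-metric on every manifold of a given dimension. To our knowledge, neither of the following questions has been answered for any $n\ge4$.
\begin{enumerate}
\item[(A)] Is $\theta$ an isomorphism for the trivial group?
\item[(B)] Is $R_n(\Gamma)$ finitely generated when $\Gamma$ is finite?
\end{enumerate}
We answer both affirmatively for $n=4$. The starting point is the classification of psc-metrics in dimension three.

\begin{theorem}[\cite{SY,GL2,Pe}; \cite{BK}, extending \cite{Mar}]\label{thm:3d}
A closed connected oriented $3$-manifold with a psc-metric is a connected sum of spherical space forms and copies of $S^1\times S^2$. Its space of psc-metrics is path connected.
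\end{theorem}

The closest earlier result is due to Kazaras. It was preceded by constructions of Carr \cite{Ca}.

\begin{theorem}[\cite{Ka}]\label{thm:Ka}
Every closed oriented psc-manifold of dimension three bounds a compact oriented psc-manifold.
\end{theorem}

The bordisms in Theorem \ref{thm:Ka} come from scalar-flat K\"ahler resolutions of quotient singularities. In general they are not spin, and a nontrivial cover of the boundary does not extend over them. We will use different bordisms.

\subsection{Bordism of three-manifolds}
Our first result applies to all finite groups, and to many infinite ones.

\begin{theorem}\label{thm:fg}
If $\Gamma$ has finitely many conjugacy classes of finite subgroups, then $P_3(\Gamma)$ is finitely generated.
\end{theorem}

When all torsion has order two we can give explicit generators. Fix an orientation and a spin structure on the round $\RP^3$. For an involution $c\in\Gamma$, let $x_c\in P_3(\Gamma)$ be the class of $\RP^3$ equipped with the cover of holonomy $c$. It depends only on the conjugacy class of $c$.

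\begin{theorem}\label{thm:two}
Assume that every element of finite order in $\Gamma$ has order at most two.
\begin{enumerate}
\item[(i)] The classes $x_c$ generate $P_3(\Gamma)$. In particular, $P_3(\Gamma)=0$ if $\Gamma$ is trivial or torsion-free.
\item[(ii)] Assume also that any two non-conjugate elements of order at most two remain non-conjugate in some finite quotient of $\Gamma$. Then $P_3(\Gamma)$ is free abelian on the $x_c$, with one generator for each conjugacy class of involutions. Its elements are distinguished by rho invariants of the Dirac operator.
\end{enumerate}
\end{theorem}

\begin{rem}
Both assumptions hold for right-angled Coxeter groups. There every nontrivial element of finite order is conjugate to a product of distinct commuting generators, and these products are distinguished in the abelianization. So the rank of $P_3(\Gamma)$ is the number of nonempty cliques in the defining graph. For example, $P_3((\Z/2)^k)\cong\Z^{2^k-1}$.
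\end{rem}

\subsection{The index map and the extension problem}
Here is the main result.

\begin{theorem}\label{thm:main}
\hfill
\begin{enumerate}
\item[(i)] The index map gives isomorphisms
\[
R_4(1)\cong KO_4(\R)=\Z,\qquad R_4(\Z/2)\cong KO_4(\R[\Z/2])=\Z^2.
\]
\item[(ii)] The group $R_4(\Gamma)$ is finitely generated for every finite $\Gamma$. More generally, this holds if $\Gamma$ has finitely many conjugacy classes of finite subgroups and $H_i(\Gamma;\Z)$ is finitely generated for $i\le4$.
\item[(iii)] If $\Gamma$ is torsion-free, then $R_4(\Gamma)\otimes\Q\cong\Q\oplus H_4(\Gamma;\Q)$.
\end{enumerate}
\end{theorem}

Part (iii) also uses the recent theorem of OpenAI \cite{OA} on rational inessentiality. Part (i) solves the simply connected spin extension problem in dimension four up to stabilization.

\begin{cor}\label{cor:ext}
Let $W$ be a compact simply connected spin $4$-manifold with a psc-metric $g$ on its nonempty boundary. Then $g$ extends to a psc-metric on $W\#k(S^2\times S^2)$ for some $k$ if and only if the Atiyah--Patodi--Singer index of $(W,g)$ vanishes.
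\end{cor}

The proofs rest on the Main Lemma of Section \ref{sec:main}. It says that certain changes of Dehn filling alter a class in $P_3(\Gamma)$ by the class of a lens space. For lens spaces themselves this is the three-term relation of Manin's modular symbols \cite{Man}. Relations of the same toric origin appear in equivariant birational geometry \cite{KPT}. Finite generation then follows from the finite generation of congruence subgroups of $SL_2(\Z)$.

We do not determine the kernel of $\theta$ on $R_4(\Gamma)$ for a general finite group. Questions (A) and (B) for $n\ge5$ are not addressed here.

\section{Preliminaries}
\subsection{Reduction to space forms}
Isotopic psc-metrics are concordant. By Theorem \ref{thm:3d}, the class of $(Y,g,\xi)$ in $P_3(\Gamma)$ therefore depends only on the manifold $Y$ and its $\Gamma$-structure $\xi$. We denote it by $[Y]$. The sphere $S^3$ bounds a psc-disc, so $[S^3]=0$.

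\begin{lemma}\label{lem:forms}
The group $P_3(\Gamma)$ is generated by spherical space forms with $\Gamma$-structures.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:3d}, a psc-manifold $Y$ is obtained from a disjoint union of space forms by $0$-surgeries. The trace of these surgeries has a psc-metric by Gajer's theorem \cite{Ga}. Seen from $Y$, the trace consists of $3$-handles attached along $2$-spheres. Hence every $\Gamma$-structure on $Y$ extends over it.
\end{proof}

Every spherical space form is of one of three types, see \cite{Or,Sc}:
\begin{itemize}
\item a lens space, including $S^3$;
\item a Seifert manifold over $S^2(2,2,m)$ with $m\ge2$;
\item a Seifert manifold over $S^2(2,3,m)$ with $m\in\{3,4,5\}$.
\end{itemize}
In the last two cases the fibres are the orbits of an effective circle action.

\subsection{Admissible slopes}
Let $T=\R^2/\Z^2$ and $\Lambda=H_1(T)=\Z^2$. A \emph{slope} is a primitive vector in $\Lambda$. A $\Gamma$-structure $\xi$ on $T\times\R^j$ determines two homomorphisms
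\[
\chi:\Lambda\to\Gamma,\qquad s:\Lambda\to\Z/2.
\]
Here $\chi$ is the holonomy of the cover, defined up to conjugation. The map $s$ is the difference between the spin structure and the one given by a $T$-invariant framing. Together with the orientation, $\chi$ and $s$ determine $\xi$ up to isomorphism.

\begin{definition}
A slope $w$ is \emph{admissible} if $\chi(w)$ is the identity and $s(w)\ne0$.
\end{definition}

\begin{lemma}\label{lem:extend}
Let $D$ be a properly embedded submanifold of codimension two in an oriented manifold $W$, and let $\xi$ be a $\Gamma$-structure on $W\setminus D$. Suppose that, near a point of each component of $D$, a circle action fixes $D$ and rotates the normal planes once. Suppose that some of the nearby orbits are the straight circles of an admissible slope in an open subset $T\times\R^j$ of $W\setminus D$. Then $\xi$ extends uniquely to $W$.
\end{lemma}
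\begin{proof}
The kernel of the surjection $\pi_1(W\setminus D)\to\pi_1(W)$ is normally generated by the normal circles. Their holonomy is trivial, so the cover extends uniquely.

The obstruction to extending the spin structure lies in $H^2(W,W\setminus D;\Z/2)$, and is computed on one normal disc for each component of $D$. Along the boundary of this disc, a rotation-invariant framing makes one full turn relative to a framing that extends over the disc. So the obstruction vanishes exactly when $s$ is nonzero on the slope. Uniqueness follows from $H^1(W,W\setminus D;\Z/2)=0$.
\end{proof}

The same argument shows that the meridian of a solid torus with a $\Gamma$-structure is admissible.

If $Q$ is a $3$-manifold with boundary $T$, we write $Q(w)$ for its Dehn filling along $w$. By Lemma \ref{lem:extend}, a $\Gamma$-structure on $Q$ extends uniquely to $Q(w)$ when $w$ is admissible.

Let $L(u,v)$ be the oriented manifold obtained from $[0,1]\times T$ by filling $\{0\}\times T$ along $u$ and $\{1\}\times T$ along $v$. If $u\ne\pm v$, it is a lens space with fundamental group $\Lambda/\langle u,v\rangle$, of order $|\det(u,v)|$. Fix $\xi$ on $[0,1]\times T$. For admissible slopes, put
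\[
\ell(u,v)=[L(u,v)]\in P_3(\Gamma)\quad\text{if }u\ne\pm v,\qquad \ell(u,\pm u)=0.
\]
Reversing the interval gives $\ell(v,u)=-\ell(u,v)$. Every lens space with a $\Gamma$-structure has the form $L(u,v)$ for some $\xi$ and some admissible $u,v$.

\section{Dehn fillings and psc-bordism}\label{sec:main}
\subsection{Statement of the Main Lemma}
We single out two kinds of manifolds $Q$ with boundary $T$, each with a set of \emph{regular} slopes.

\smallskip\noindent
\emph{Type I.} Let $\sigma=\mathrm{diag}(1,-1)$, and let $Q$ be the quotient of $T\times[-1,1]$ by the free involution
\begin{equation}\label{eq:klein}
(\vartheta,t)\mapsto\bigl(\sigma\vartheta+(\tfrac12,0),\,-t\bigr).
\end{equation}
This is the orientable interval bundle over the Klein bottle. A slope is regular if it is not an eigenvector of $\sigma$.

\smallskip\noindent
\emph{Type II.} Let $Q$ be a Seifert manifold over the disc with three exceptional fibres, of multiplicities $2,3,m$, where $m\in\{3,4,5\}$. Let $h\in\Lambda$ be the class of a fibre. A slope $u$ is regular if $|\det(u,h)|=1$.

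\begin{mlemma}
\hfill
\begin{enumerate}
\item[(a)] For every $\Gamma$-structure on $[0,1]\times T$ and all admissible slopes $u,v,w$,
\[
\ell(u,w)=\ell(u,v)+\ell(v,w).
\]
\item[(b)] Let $Q$ be of type I or II, with a $\Gamma$-structure. If $u$ and $v$ are regular admissible slopes, then
\[
[Q(u)]-[Q(v)]=\pm\,\ell(u,v).
\]
\end{enumerate}
\end{mlemma}

\subsection{Proof of the Main Lemma: outline}
If two of the slopes agree up to sign, the statements are immediate, so we exclude this case. The Main Lemma then follows from three claims. In each claim the $\Gamma$-structure is required to induce the given ones on the boundary.

\begin{claim}\label{cl:1}
There is a compact psc-manifold with a $\Gamma$-structure whose boundary is
$L(u,v)\sqcup L(v,w)\sqcup L(w,u)$.
\end{claim}
\begin{claim}\label{cl:2}
If $Q$ is of type I, there is a compact psc-manifold with a $\Gamma$-structure whose boundary is
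$Q(u)\sqcup-Q(v)\sqcup\pm L(u,v)$.
\end{claim}
\begin{claim}\label{cl:3}
The same holds if $Q$ is of type II.
\end{claim}

The curvature statements used below are proved in Appendix \ref{app}.

For the first two claims we use the following toric construction. Let $S$ be either $S^5\subset\mathbf C^3$ or $S^3\times S^3\subset\mathbf C^4$, with its standard metric. The coordinate torus $T^k$, where $k=3$ or $4$, acts on $S$. The orbit space is a polygon $\Pi$ with $k$ sides, one for each coordinate hyperplane.

Label each side by a slope, so that adjacent labels are linearly independent. Send each coordinate circle to the circle in $T$ given by the corresponding label. This defines a surjection $T^k\to T$. Let $K$ be its kernel, and put $X=S/K$.

Since the labels are primitive, $K$ meets each coordinate circle trivially. Since adjacent labels are independent, $K$ meets the stabilizer of a point over a vertex in a finite group. Hence $X$ is a closed oriented $4$-orbifold with a $T$-action, and it is smooth except possibly at the $k$ points over the vertices. It has the following properties.
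\begin{itemize}
\item The points of $S$ with positive real coordinates identify the part of $X$ over the interior of $\Pi$ with $T\times\operatorname{int}\Pi$.
\item Over an open side with label $w$ lies a surface. The circle of slope $w$ fixes this surface and rotates its normal planes once.
\item The link of the point over a vertex with adjacent labels $w,w'$ is $L(w,w')$.
\end{itemize}
The quotient metric on $X$ has positive scalar curvature by Lemma \ref{lem:quot}.

\subsection{Proof of Claim \ref{cl:1}}
Take $S=S^5$, and label the sides of the triangle by $u,v,w$ in cyclic order. Remove conical neighbourhoods of the three points over the vertices. By Lemma \ref{lem:neck}, the remaining manifold $W$ has a psc-metric which is a product near the boundary.

The boundary of $W$ is $L(u,v)\sqcup L(v,w)\sqcup L(w,u)$. Give $T\times\operatorname{int}\Pi$ the $\Gamma$-structure determined by $\chi$ and $s$. The three labels are admissible, so this structure extends over $W$ by Lemma \ref{lem:extend}. By uniqueness of extensions, it induces the given structures on the boundary. \qed

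\subsection{Proof of Claim \ref{cl:2}}
Take $S=S^3\times S^3$, with coordinates $(z_1,z_2)$ and $(z_1',z_2')$. Then $\Pi=[0,1]^2$, with coordinates $x=|z_1|^2$ and $y=|z_1'|^2$. Label its sides as follows:
\[
\{x=0\}:\ u,\qquad \{y=0\}:\ \sigma u,\qquad \{x=1\}:\ \sigma v,\qquad \{y=1\}:\ v.
\]
Adjacent labels are independent, because $u$ and $v$ are regular and $u\ne\pm v$.

The surjection $T^4\to T$ intertwines the exchange of the two factors of $S$ with $\sigma$. So this exchange descends to an isometry of $X$. Compose it with the action of $(\frac12,0)\in T$. We obtain an orientation-preserving isometric involution $\tau$ of $X$, given over the interior of $\Pi$ by
\[
\tau(\vartheta,x,y)=\bigl(\sigma\vartheta+(\tfrac12,0),\,y,\,x\bigr).
\]
This map has no fixed points, and $\tau$ exchanges the sides of $\Pi$ in pairs. Thus the only fixed points of $\tau$ in $X$ are the two points over $(0,0)$ and $(1,1)$.

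It follows that $X/\tau$ is a psc-orbifold which is smooth away from three points. These lie over $(0,0)$, over $(1,1)$, and over the pair $\{(0,1),(1,0)\}$. Comparison with \eqref{eq:klein} shows that their links are $Q(u)$, $Q(v)$ and $L(u,v)$. It also identifies the part of $X/\tau$ over the interior of $\Pi$ with $\operatorname{int}Q\times\R$, the first two points lying at opposite ends of $\R$.

Remove conical neighbourhoods of the three points and apply Lemma \ref{lem:neck}. Give $\operatorname{int}Q\times\R$ the $\Gamma$-structure of $Q$. What remains are the two surfaces over the sides $\{x=0\}$ and $\{y=1\}$. Near them, the half $\{y>x\}$ of the square gives the local picture in Lemma \ref{lem:extend}, with slopes $u$ and $v$. These slopes are admissible, so the structure extends. \qed

\subsection{Proof of Claim \ref{cl:3}}
Start with $Q\times[0,1]$. Fill $\p Q\times[0,\frac13]$ along $u$ and $\p Q\times[\frac23,1]$ along $v$, in each case by gluing in the product of a solid torus and an interval. After smoothing corners, we obtain a manifold $W$ with boundary $Q(u)\sqcup-Q(v)\sqcup\pm L(u,v)$. The $\Gamma$-structure extends to $W$, since $u$ and $v$ are admissible.

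Because $|\det(u,h)|=|\det(v,h)|=1$, the circle action on $Q$ extends freely over both solid tori. Thus $W$ is a circle orbibundle over
\[
B=\bigl(S^2(2,3,m)\times[0,1]\bigr)\setminus\operatorname{int}D^3,
\]
where $D^3$ is a small ball in the smooth part.

The orbifold $S^2(2,3,m)$ has a round metric. Apply Lemma \ref{lem:neck} at the centre of $D^3$ to the product metric. This gives a psc-metric on $B$ which is a product near the boundary. Choose a connection which is a product on the same collars, and make the fibres short. By Lemma \ref{lem:fibre}, we obtain the required psc-metric on $W$. This proves Claim \ref{cl:3}, and with it the Main Lemma. \qed

\section{Proof of Theorem \ref{thm:fg}}
The holonomy of a $\Gamma$-cover of a space form lies in a finite subgroup of $\Gamma$. By Lemma \ref{lem:forms}, $P_3(\Gamma)$ is therefore generated by the images of $P_3(G)$, where $G$ runs through representatives of the conjugacy classes of finite subgroups. So we may assume that $\Gamma$ is finite. A compact manifold then has only finitely many $\Gamma$-structures up to isomorphism.

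\subsection{Lens spaces and modular symbols}
\begin{lemma}\label{lem:lens}
If $\Gamma$ is finite, the classes of lens spaces generate a finitely generated subgroup of $P_3(\Gamma)$.
\end{lemma}
\begin{proof}
It suffices to treat one $\Gamma$-structure $\xi$ on $[0,1]\times T$. Let $\mathcal A$ be its set of admissible slopes, which we may assume to be nonempty. Put $N=2|\Gamma|$ and
\[
\Delta=\ker\bigl(SL_2(\Z)\to SL_2(\Z/N)\bigr).
\]
This group has finite index in $SL_2(\Z)$, so it is finitely generated.

Both $\chi$ and $s$ are trivial on $N\Lambda$. Hence each $\gamma\in\Delta$, viewed as a diffeomorphism of $T$, preserves the isomorphism class of $\xi$. In particular, $\Delta$ preserves $\mathcal A$, and
\begin{equation}\label{eq:inv}
\ell(\gamma u,\gamma v)=\ell(u,v)\qquad(u,v\in\mathcal A,\ \gamma\in\Delta).
\end{equation}
Since $SL_2(\Z)$ is transitive on slopes, $\Delta$ has finitely many orbits on $\mathcal A$. Choose representatives $u_0,\dots,u_r$, and define $\varphi(\gamma)=\ell(u_0,\gamma u_0)$. By part (a) of the Main Lemma and \eqref{eq:inv},
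\[
\varphi(\gamma\gamma')=\ell(u_0,\gamma u_0)+\ell(\gamma u_0,\gamma\gamma'u_0)=\varphi(\gamma)+\varphi(\gamma').
\]
So $\varphi$ is a homomorphism, and its image is finitely generated. In the same way,
\[
\ell(u_0,\gamma u_i)=\varphi(\gamma)+\ell(u_0,u_i),\qquad \ell(u,v)=\ell(u_0,v)-\ell(u_0,u).
\]
Thus every $\ell(u,v)$ lies in the subgroup generated by $\varphi(\Delta)$ and the classes $\ell(u_0,u_i)$.
\end{proof}

\subsection{The remaining space forms}
Let $Y$ be a space form fibred over $S^2(2,2,m)$. Remove a neighbourhood of a fibre of multiplicity $m$. The complement is Seifert fibred over a disc with two fibres of multiplicity two, so it is the manifold $Q$ of type I. Thus $Y=Q(u)$. The slope $u$ is regular, since otherwise $Y$ would be doubly covered by $S^1\times S^2$.

Now let $Y$ be fibred over $S^2(2,3,m)$. Removing a neighbourhood of an ordinary fibre gives $Y=Q(u)$, with $Q$ of type II and $u$ regular. Such a $Q$ is determined by its Seifert invariants modulo the multiplicities, so only finitely many $Q$ occur.

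In both cases $u$ is admissible for the restriction $\xi$ of the $\Gamma$-structure to $Q$. There are finitely many pairs $(Q,\xi)$. For each pair that occurs, fix one regular admissible slope $v$. By part (b) of the Main Lemma,
\[
[Y]=[Q(v)]\pm\ell(u,v).
\]
Hence $P_3(\Gamma)$ is generated by lens spaces and finitely many further classes. Lemma \ref{lem:lens} completes the proof of Theorem \ref{thm:fg}. \qed

\section{Proof of Theorem \ref{thm:two}}
Throughout this section, every element of finite order in $\Gamma$ has order at most two.

\subsection{Filling the Seifert fibres}
\begin{lemma}\label{lem:seifert}
The class of every space form in $P_3(\Gamma)$ is a sum of classes of lens spaces.
\end{lemma}
\begin{proof}
Let $Y$ be a space form that is not a lens space. Its Seifert fibration has a fibre of multiplicity two. Let $T$ be the boundary of an invariant solid torus around that fibre, let $\mu$ be its meridian, and let $h$ be the class of an ordinary fibre in $T$.

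The slope $\mu$ is admissible and $|\det(\mu,h)|=2$. Both vectors are nonzero modulo two, so $h=\mu+2\lambda$ for some $\lambda\in\Lambda$. The element $\chi(\lambda)$ has finite order, because $\pi_1(Y)$ is finite. Therefore
\[
\chi(h)=\chi(\mu)\chi(\lambda)^2=1,\qquad s(h)=s(\mu)\ne0.
\]
Thus $h$ is admissible.

Consider the disc orbibundle $X=Y\times_{S^1}D^2$ over the round base of the fibration. Its boundary is $Y$. It has three isolated singular points, one over each cone point, and their links are lens spaces. Give $D^2$ a rotation-invariant metric of nonnegative curvature which is cylindrical near the boundary. By Lemma \ref{lem:fibre}, $X$ has a psc-metric which is a product near $Y$. Remove neighbourhoods of the singular points using Lemma \ref{lem:neck}.

The complement of the zero section in $X$ is $Y\times(0,1]$, and the normal circles of the zero section are the ordinary fibres. Since $h$ is admissible, Lemma \ref{lem:extend} extends the $\Gamma$-structure over the resulting bordism.
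\end{proof}

\subsection{The Euclidean algorithm}
We now prove part (i). By Lemmas \ref{lem:forms} and \ref{lem:seifert}, it suffices to express each $\ell(u,v)$ in terms of the $x_c$. We use induction on $p=|\det(u,v)|$. If $p\le1$, then $\ell(u,v)=0$.

Suppose that $p\ge2$. After changing the sign of $v$ if necessary, write
\[
v=au+p\lambda,\qquad \det(u,\lambda)=1.
\]
We are free to add multiples of $u$ to $\lambda$. The homomorphism $\chi$ factors through the finite cyclic group $\Lambda/\langle u,v\rangle$, so its image has order one or two.

\smallskip\noindent
\emph{Case 1: $\chi$ is trivial.} Since $s(u)\ne0$, we can choose $\lambda$ with $s(\lambda)\neq0$. Then $\lambda$ is admissible. Adding $2u$ to $\lambda$ preserves this property and changes $a$ by $2p$, so we can arrange $|a|\le p$. In fact $|a|<p$, because $v$ is primitive. The Main Lemma gives
\[
\ell(u,v)=\ell(u,\lambda)+\ell(\lambda,v).
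\]
The first term is $[S^3]=0$. The second has determinant of absolute value $|a|<p$, so the induction hypothesis applies.

\smallskip\noindent
\emph{Case 2: the image of $\chi$ is $\{1,c\}$ with $c\ne1$.} The kernel of $\chi$ is $\Z u+2\Lambda$. Hence a slope is admissible exactly when it is congruent to $u$ modulo two. In particular, $a$ is odd and $p$ is even, and we can choose $\lambda$ so that $0<a<p$. The slope $w=u+2\lambda$ is admissible, and
\[
\det(u,w)=2,\qquad |\det(w,v)|=|p-2a|<p.
\]
In the relation $\ell(u,v)=\ell(u,w)+\ell(w,v)$, the induction hypothesis applies to the second term. The first term is the class of $\RP^3$ with holonomy $c$, for some orientation and spin structure.

The Dirac operators of the two spin structures on the round $\RP^3$ have eta invariants $\frac14$ and $-\frac14$, see \cite{Ba}. Reversing the orientation changes the sign of the eta invariant. So an orientation-reversing isometry identifies each of these spin manifolds with the opposite of the other. Hence $\ell(u,w)=\pm x_c$, which proves (i).

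\subsection{Rho invariants}
For a finite-dimensional unitary representation $\alpha$ of $\Gamma$, put
\[
\rho_\alpha(Y)=\tfrac12\bigl(\eta(D_Y\otimes\alpha)-\dim\alpha\cdot\eta(D_Y)\bigr).
\]
If $Y=\p W$ and the $\Gamma$-structure extends to $W$, then the Atiyah--Patodi--Singer theorem \cite{APS} gives
\begin{equation}\label{eq:aps}
\ind(D_W\otimes\alpha)-\dim\alpha\cdot\ind D_W=-\rho_\alpha(Y).
\end{equation}
Both indices vanish when $W$ has a psc-metric. So $\rho_\alpha$ is a homomorphism $P_3(\Gamma)\to\R$, as observed by Botvinnik and Gilkey \cite{BG}.

On $\RP^3$, twisting by the nontrivial real line bundle exchanges the two spin structures. The multiplicity of $-1$ as an eigenvalue of $\alpha(c)$ is $\frac12(\dim\alpha-\operatorname{tr}\alpha(c))$. Therefore
\begin{equation}\label{eq:rho}
\rho_\alpha(x_c)=\pm\tfrac18\bigl(\dim\alpha-\operatorname{tr}\alpha(c)\bigr),
\end{equation}
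with a sign independent of $\alpha$ and $c$.

Suppose that all $\rho_\alpha$ vanish on $\sum n_ix_{c_i}$, where $c_1,\dots,c_r$ are pairwise non-conjugate involutions. Under the assumption in (ii), a product of finitely many finite quotients gives a finite quotient of $\Gamma$ in which $1,c_1,\dots,c_r$ are pairwise non-conjugate. By \eqref{eq:rho},
\[
\sum_i n_i\bigl(f(1)-f(c_i)\bigr)=0
\]
for every character $f$ of this quotient, and hence for every class function on it. Taking $f$ to be the indicator of the conjugacy class of $c_i$ gives $n_i=0$. This proves Theorem \ref{thm:two}. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ext}}
\subsection{The index isomorphisms}
In dimension four the half-spinor bundles are quaternionic. So the index of the Dirac operator twisted by a real flat bundle is even whenever the boundary has a psc-metric. For the trivial group, $\theta$ is $\frac12\ind D_W$. For $\Z/2$ it is the pair
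\[
\bigl(\tfrac12\ind D_W,\ \tfrac12\ind(D_W\otimes\varepsilon)\bigr),
\]
where $\varepsilon$ is the sign representation.

The group $\Omega_4^{\Spin}\cong\Z$ is generated by the K3 surface, whose index is $2$. The map $P_4(1)\to\Omega_4^{\Spin}$ is zero by the Lichnerowicz theorem, and $P_3(1)=0$ by Theorem \ref{thm:two}. By \eqref{eq:stolz}, $R_4(1)$ is infinite cyclic and generated by K3. So $\theta$ is an isomorphism.

For $\Z/2$ we use two standard bordism groups, see \cite{KT}. The group $\Omega_4^{\Spin}(B\Z/2)\cong\Z$ is generated by K3 with the trivial cover. The group $\Omega_3^{\Spin}(B\Z/2)\cong\Z/8$ is generated by $\RP^3$. Theorem \ref{thm:two} gives $P_3(\Z/2)=\Z x_c$, so \eqref{eq:stolz} becomes
\[
0\to\Z\to R_4(\Z/2)\to 8\Z\,x_c\to0.
\]
Thus $R_4(\Z/2)$ is free on K3 and any class $W$ with boundary $8x_c$. We have $\theta(\mathrm{K3})=(1,1)$. By \eqref{eq:aps} and \eqref{eq:rho}, the two indices of $W$ differ by $8\cdot\frac14=2$, so $\theta(W)=(j,j\pm1)$ for some integer $j$. These two vectors form a basis of $\Z^2$. This proves (i).

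\subsection{Finite generation and torsion-free groups}
Under the assumptions of (ii), the Atiyah--Hirzebruch spectral sequence shows that $\Omega_4^{\Spin}(B\Gamma)$ is finitely generated. So is $P_3(\Gamma)$, by Theorem \ref{thm:fg}. Now (ii) follows from \eqref{eq:stolz}.

If $\Gamma$ is torsion-free, then $P_3(\Gamma)=0$. Hence $R_4(\Gamma)$ is the cokernel of $P_4(\Gamma)\to\Omega_4^{\Spin}(B\Gamma)$. The signature and the fundamental class identify $\Omega_4^{\Spin}(B\Gamma)\otimes\Q$ with $\Q\oplus H_4(\Gamma;\Q)$.

A closed spin psc-manifold of dimension four has zero signature. By \cite[Theorem 1.1]{OA}, the fundamental class of any closed connected oriented psc-manifold $M$ of dimension at least two vanishes in $H_*(B\pi_1M;\Q)$. Every map $M\to B\Gamma$ factors through $B\pi_1M$. So the image of $P_4(\Gamma)$ is rationally zero, which proves (iii). \qed

\subsection{Extending a metric from the boundary}
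We prove Corollary \ref{cor:ext}. Connected sum with $S^2\times S^2$ does not change the index. So the index condition is necessary, by the Lichnerowicz formula.

Conversely, suppose that the index vanishes. By Theorem \ref{thm:two}, the spin manifold $(\p W,g)$ bounds a spin psc-manifold $W_0$. Spin surgeries on points and circles in the interior make $W_0$ connected and simply connected. They preserve positive scalar curvature by \cite{GL1,SY}.

The closed spin manifold $W\cup-W_0$ has index zero, so it is spin null-bordant. Its Euler characteristic is even, and equals $\chi(W)+\chi(W_0)$. After adding copies of $S^2\times S^2$ to one side, we may assume that $\chi(W)=\chi(W_0)$.

We now use the following case of Kreck's theorem \cite[Theorem 2]{Kr}. Two compact simply connected spin $4$-manifolds with the same spin boundary and the same Euler characteristic, whose union is spin null-bordant, become diffeomorphic relative to the boundary after adding enough copies of $S^2\times S^2$ to both. Interior connected sums of $W_0$ with $S^2\times S^2$ carry psc-metrics extending $g$. This proves the corollary. \qed

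\appendix
\section{}\label{app}
We collect the three standard curvature facts used above. All of them are local computations, so they apply to orbifolds in uniformizing charts.

\subsection{Quotients}
\begin{lemma}\label{lem:quot}
Let a compact group $K$ act isometrically, with finite stabilizers, on $S^5$ or $S^3\times S^3$. If the quotient has dimension four, it has positive scalar curvature.
\end{lemma}
\begin{proof}
By O'Neill's formula, the sectional curvature of a plane in the quotient is at least that of its horizontal lift. This settles the case of $S^5$.

On $S^3\times S^3$, the curvature of the plane spanned by orthonormal vectors $e,e'$ is
\[
|\pi_1e\wedge\pi_1e'|^2+|\pi_2e\wedge\pi_2e'|^2,
\]
where $\pi_1,\pi_2$ are the projections to the factors. One of these projections has rank at least two on the four-dimensional horizontal space. So the sum over pairs from an orthonormal basis of that space is positive.
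\end{proof}

\subsection{Small fibres}
\begin{lemma}\label{lem:fibre}
Let $B$ be a compact psc-orbifold, and let $E\to B$ be a circle orbibundle with a connection. Let $F$ be a compact manifold with an isometric circle action and nonnegative scalar curvature. Then $E\times_{S^1}F$ has a psc-metric. It is a product near the boundary if the metrics and the connection are.
\end{lemma}
\begin{proof}
The connection defines a Riemannian submersion to $B$ with totally geodesic fibres isometric to $F$, see \cite[9.59]{Be}. Multiply the fibre metric by $\epsilon^2$. By \cite[9.70]{Be}, the scalar curvature becomes
\[
\mathrm{Scal}_B+\epsilon^{-2}\,\mathrm{Scal}_F-\epsilon^2|A|^2,
\]
where $A$ is the O'Neill tensor for $\epsilon=1$. This is positive for small $\epsilon$. The construction preserves product collars.
\end{proof}

\subsection{Necks}
\begin{lemma}\label{lem:neck}
Let $x$ be a smooth point or an isolated singular point in the interior of a psc-orbifold of dimension at least three. The complement of a conical neighbourhood of $x$ has a psc-metric which is a product near the new boundary component and is unchanged away from $x$.
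\end{lemma}
\begin{proof}
Apply the Gromov--Lawson construction \cite{GL1} in a uniformizing ball around $x$. It replaces a punctured ball by a hypersurface in the product of the ball with $\R$, defined using only the distance to $x$. It then deforms the metric on a small distance sphere linearly to the round metric in normal coordinates. Both steps are invariant under the isotropy group, so the resulting metric descends to the orbifold.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APS} M. Atiyah, V. Patodi, I. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).
\bibitem{BK} R. Bamler, B. Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.
\bibitem{Ba} C. B\"ar, \emph{The Dirac operator on space forms of positive curvature}, J. Math. Soc. Japan 48 (1996).
\bibitem{Be} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
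\bibitem{BG} B. Botvinnik, P. Gilkey, \emph{The eta invariant and metrics of positive scalar curvature}, Math. Ann. 302 (1995).
\bibitem{Ca} R. Carr, \emph{Construction of manifolds of positive scalar curvature}, Trans. Amer. Math. Soc. 307 (1988).
\bibitem{Ga} P. Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. 5 (1987).
\bibitem{GL1} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).
\bibitem{GL2} M. Gromov, H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem{Ka} D. Kazaras, \emph{Desingularizing positive scalar curvature 4-manifolds}, arXiv:1905.05306.
\bibitem{KT} R. Kirby, L. Taylor, \emph{Pin structures on low-dimensional manifolds}, London Math. Soc. Lecture Note Ser. 151 (1990).
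\bibitem{KPT} M. Kontsevich, V. Pestun, Yu. Tschinkel, \emph{Equivariant birational geometry and modular symbols}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem{Man} Yu. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).
\bibitem{Mar} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).
\bibitem{OA} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.
\bibitem{Or} P. Orlik, \emph{Seifert Manifolds}, Lecture Notes in Math. 291, Springer, 1972.
\bibitem{Pe} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem{PS} P. Piazza, T. Schick, \emph{Groups with torsion, bordism and rho invariants}, Pacific J. Math. 232 (2007).
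\bibitem{SZ} T. Schick, V. F. Zenobi, \emph{Positive scalar curvature due to the cokernel of the classifying map}, SIGMA 16 (2020), 129.
\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{Sc} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983).
\bibitem{St1} S. Stolz, \emph{Positive scalar curvature metrics: existence and classification questions}, Proc. ICM Z\"urich 1994, Birkh\"auser, 1995.
\bibitem{St2} S. Stolz, \emph{Concordance classes of positive scalar curvature metrics}, preprint, 1998.
\end{thebibliography}
\end{document}
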